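# The Bahri–Coron theorem for the $p$-Laplacian and the quaternionic contact Yamabe problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We run the barycenter method with maxima of bubbles in place of sums, and settle two problems. First, for every $1<p<N$, the critical $p$-Laplace equation has a positive solution on every smooth bounded domain with nontrivial integral homology. Second, every closed connected quaternionic contact manifold has a conformal metric of constant qc scalar curvature.

## 1. Introduction

Ndiaye, Sire and Sun [NSS] solve fractional Yamabe problems without a positive mass theorem, using the barycenter method of Bahri and Coron [BC]. The key point is that the individual energy errors of $k$ bubbles grow linearly in $k$, while their interaction grows faster. For large $k$ the energy therefore drops below the $k$-bubble level. This is topologically impossible unless a solution exists. We apply this idea to two other problems.

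### 1.1. The critical $p$-Laplace equation

Let $\Omega\subset\mathbb R^N$ be a smooth bounded domain, $1<p<N$, and $q=Np/(N-p)$. Consider
$$-\Delta_pu=u^{q-1},\qquad u>0\ \text{ in }\Omega,\qquad u\in W_0^{1,p}(\Omega).\tag{1}$$

For $p=2$, Bahri and Coron proved existence when $H_d(\Omega;\mathbb Z/2)\ne0$ for some $d\ge1$. Nonzero rational homology in an odd degree also suffices; see Brezis [Br], who asks whether non-contractibility is enough.

For $p\ne2$, existence is known for certain symmetric domains (Mercuri–Pacella [MP]) and for domains with a small hole (Mercuri–Sciunzi–Squassina [MSS]). The latter result was proved for $2N/(N+2)<p\le2$, and extends to all $p$ by the later classification theorems [Ve, Sc]. Existence under the Bahri–Coron hypothesis is stated as an open problem in [MSS].

**Theorem A.** *Let $1<p<N$. If $H_m(\Omega;\mathbb Z)\ne0$ for some $m\ge1$, then (1) has a solution.*

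This solves the problem of [MSS] under a weaker hypothesis. To my knowledge it is new even for $p=2$, because it allows homology consisting only of odd torsion. An example is a regular neighbourhood in $\mathbb R^5$ of a disc attached to a circle by a map of degree 3.

By the Hurewicz and Whitehead theorems, Theorem A answers Brezis's question except for acyclic domains with nontrivial perfect fundamental group. We do not treat those domains.

### 1.2. The qc Yamabe problem

A quaternionic contact (qc) structure [Bi] on $M^{4n+3}$ is a distribution $H$ of corank three with a conformal class of metrics $[g]$. Locally $H=\ker(\eta_1,\eta_2,\eta_3)$ and $d\eta_i|_H=2g(I_i\cdot,\cdot)$, where $I_1,I_2,I_3$ satisfy the quaternion relations. In dimension 7 we include, as usual, the integrability condition needed for the Biquard connection. The qc Yamabe problem asks for a metric in $[g]$ of constant qc scalar curvature.

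Wang [Wa] proved that the qc Yamabe constant satisfies $\lambda(M)\le\lambda(S^{4n+3})$, and that strict inequality gives a solution. Ivanov and Petkov [IP] proved strict inequality unless $M$ is *spherical*, that is, locally qc conformal to the sphere. This left the spherical case, for which Shi and Wang [SW] proposed a positive mass conjecture.

**Theorem B.** *Every closed connected qc manifold has a conformal metric of constant qc scalar curvature.*

We do not claim that this metric is a minimizer. The spherical case of the CR Yamabe problem was solved by Gamara and Yacoub [GY], also by the barycenter method.

### 1.3. Method

The usual test functions $\sum t_iu_i$ are poorly suited to a nonlinear operator. We use $\max_i t_iu_i$ instead. A maximum of subsolutions is a subsolution, which bounds the energy by that of $k$ bubbles, up to $o(1)$.

Taking the maximum also discards the overlap $\min(u_i,u_j)$. By Sobolev's inequality this saves energy at least of order $\|\min(u_i,u_j)\|_q^p$. It loses $L^q$ mass only of order $\|\min(u_i,u_j)\|_q^q$. Since $q>p$, the saving dominates. This replaces the usual interaction expansions.

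Odd torsion is handled by divided powers of odd-degree cycles, a classical construction for symmetric products. We locate bubbles through the measure $u_+^q\,dv$. A similar localization appears in the recent work of Chen and Ma [CM] on Riemannian equations with potentials.

## 2. A general existence theorem

Let $X$ be a compact smooth manifold, possibly with boundary, with a smooth positive measure $dv$. Let $\nabla$ be the gradient along a subbundle of $TX$ equipped with a metric. Fix a smooth function $h\ge0$ and exponents $1<p<q<\infty$. Put $q'=q/(q-1)$ and
$$e(u)=|\nabla u|^p+h|u|^p,\qquad A(u)=\int e(u),\qquad B(u)=\int u_+^q.$$
We assume the Sobolev inequality
$$\|u\|_q^p\le C_SA(u)\tag{2}$$
on $C_c^\infty(\operatorname{int}X)$. Let $E$ be the completion of this space in the norm $\|u\|=A(u)^{1/p}$. We freely use the chain rule, the continuity of $\max$ and $\min$ on $E\times E$, and the equality $\nabla u=\nabla w$ a.e. on $\{u=w\}$.

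The functional $J=A/p-B/q$ is $C^1$, with $J'(u)=\mathcal Lu-u_+^{q-1}$, where
$$\langle\mathcal Lu,\varphi\rangle=\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi+h|u|^{p-2}u\varphi .$$
Testing with the negative part of $u$ gives
$$\|u_-\|^{p-1}\le\|J'(u)\|.\tag{3}$$

**Theorem C.** *Suppose that $\kappa>0$ and a compact polyhedron $K\subset X$ satisfy the following.*

**(H1)** *The map $H_d(K;\mathbb F)\to H_d(X;\mathbb F)$ is nonzero for some $d\ge1$ and some finite prime field $\mathbb F$, where $d$ is odd or $\mathbb F=\mathbb Z/2$.*

**(H2)** *If $J$ has no nonzero critical point, then every bounded sequence with $J'(u_j)\to0$ has a subsequence such that, weakly,*
$$(u_j)_+^q\,dv\to\kappa(\delta_{x_1}+\dots+\delta_{x_k}).$$
*Here $k\ge0$ and the points $x_i\in X$ need not be distinct.*

**(H3)** *For small $\varepsilon>0$ there are continuous maps $K\ni a\mapsto u_{a,\varepsilon}\in E$, with each $u_{a,\varepsilon}$ bounded and nonnegative, such that:*

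- *(i) $A(u_{a,\varepsilon})\le\kappa$ and $\kappa-C_0\varepsilon^p\le B(u_{a,\varepsilon})\le\kappa$, for a constant $C_0>0$.*
- *(ii) $\langle\mathcal Lu_{a,\varepsilon},\varphi\rangle\le\int(u_{a,\varepsilon}^{q-1}+g_{a,\varepsilon})\varphi$ for all $0\le\varphi\in E$, where $\sup_a\|g_{a,\varepsilon}\|_{q'}\to0$ as $\varepsilon\to0$.*
- *(iii) If $\varepsilon_j\to0$ and $a_j\to a$, then $u_{a_j,\varepsilon_j}^q\,dv\to\kappa\delta_a$ weakly, and $u_{a_j,\varepsilon_j}/\varepsilon_j\to G_a$ a.e., where $G_a\notin L^q$ depends only on $a$.*

*Then $J$ has a nonzero critical point. It is nonnegative by (3).*

To prove this, set $\theta=p/(q-p)$. On the open cone $\mathcal C=\{B>0\}$ define
$$F(u)=\frac{A(u)^{1+\theta}}{\kappa B(u)^\theta},\qquad \mu(u)=\frac{u_+^q\,dv}{B(u)}.$$
Both are invariant under multiplication of $u$ by positive constants. By (2), $\inf F>0$. We write $|\cdot|$ for the bounded-Lipschitz norm on measures, which metrizes weak convergence of probability measures on $X$.

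## 3. The energy of a maximum of bubbles

Let $\Sigma_k=\{t\in[0,1]^k:\sum t_i=1\}$. For $(a,t)\in K^k\times\Sigma_k$ write
$$u_i=u_{a_i,\varepsilon},\qquad w_i=t_iu_i,\qquad v=\max_iw_i,\qquad \chi_i=\frac{\mathbf 1_{\{w_i=v\}}}{\#\{j:w_j=v\}}.$$
Then $\sum\chi_i=1$. With $\alpha_i=\int\chi_ie(u_i)$ and $\beta_i=\int\chi_iu_i^q$ we have
$$A(v)=\sum t_i^p\alpha_i,\qquad B(v)=\sum t_i^q\beta_i.\tag{4}$$
In this section, limits are taken as $\varepsilon\to0$ with $k$ fixed.

**Lemma 1.** *Uniformly in $(a,t)$, we have $A(v)\le\sum t_i^p\beta_i+o(1)$.*

*Proof.* This is a form of Kato's inequality. Put
$$\chi_i^m=\frac{\exp(mw_i)}{\sum_j\exp(mw_j)},\qquad \xi_i=|\nabla w_i|^{p-2}\nabla w_i.$$
Since $\nabla\chi_i^m=m\chi_i^m\sum_j\chi_j^m(\nabla w_i-\nabla w_j)$, monotonicity of $y\mapsto|y|^{p-2}y$ gives
$$\sum_i\xi_i\cdot\nabla\chi_i^m=\frac m2\sum_{i,j}\chi_i^m\chi_j^m(\xi_i-\xi_j)\cdot(\nabla w_i-\nabla w_j)\ge0.$$
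Apply (H3)(ii) to $u_i$ with $\varphi=\chi_i^mv\in E$, multiply by $t_i^{p-1}$, and sum. Dropping the nonnegative term just computed, we get
$$\sum_i\int\chi_i^m\left(\xi_i\cdot\nabla v+hw_i^{p-1}v\right)\le\sum_it_i^{p-1}\int\chi_i^m\left(u_i^{q-1}+g_{a_i,\varepsilon}\right)v.$$
As $m\to\infty$, $\chi_i^m\to\chi_i$ pointwise. Almost everywhere on $\{\chi_i>0\}$ we have $v=w_i$ and $\nabla v=\nabla w_i$. Dominated convergence therefore yields
$$A(v)\le\sum t_i^p\beta_i+\kappa^{1/q}\sum\|g_{a_i,\varepsilon}\|_{q'}.\qquad\square$$

**Lemma 2.** *Let $\varepsilon\to0$ along a sequence, with $(a,t)$ varying arbitrarily. If $\liminf F(v)\ge k$, then*
$$F(v)\to k,\qquad t_i\to\frac1k,\qquad\beta_i\to\kappa,\qquad\Big|\mu(v)-\frac1k\sum\delta_{a_i}\Big|\to0.$$
*In particular, $\limsup_{\varepsilon\to0}\sup_{(a,t)}F(v)\le k$.*

*Proof.* Passing to subsequences, we may assume that $a$ converges, $t_i\to\tau_i$ and $\beta_i\to b_i\le\kappa$. Since $v\ge t_iu_i$ for every $i$, we have $\sum\tau_i^qb_i=\lim B(v)\ge k^{-q}\kappa>0$. Lemma 1 and Hölder's inequality give
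$$k\kappa\le\limsup\kappa F(v)\le\frac{(\sum\tau_i^pb_i)^{1+\theta}}{(\sum\tau_i^qb_i)^\theta}\le\sum b_i\le k\kappa.$$
Hence $F(v)\to k$ and every $b_i$ equals $\kappa$. Equality in Hölder's inequality forces $\tau_i=1/k$.

Moreover $\int(1-\chi_i)u_i^q=B(u_i)-\beta_i\to0$. Thus $v^q-k^{-q}\sum u_i^q\to0$ in $L^1$, and (H3)(iii) gives the assertion about $\mu(v)$. $\square$

**Lemma 3.** *There is $k_0\ge2$ such that, for $k=k_0$ and all small $\varepsilon$, we have $F(v)<k$ on all of $K^k\times\Sigma_k$.*

*Proof.* Let $R=48\theta C_0C_S$. There is $r>0$ such that, for all small $\varepsilon$,
$$\|\min(u_{a,\varepsilon},u_{b,\varepsilon})\|_q^p\ge R\varepsilon^p\qquad\text{if }a,b\in K,\ \operatorname{dist}(a,b)<r.\tag{5}$$
Otherwise (5) would fail along sequences $\varepsilon_j\to0$ and $a_j,b_j\to a$. Fatou's lemma and (H3)(iii) would then give $G_a\in L^q$.

Partition $K$ into $n_0$ sets of diameter less than $r$, and take $k=k_0=2n_0$. Given $k$ points, pair them within each set, leaving at most one point unpaired per set. This gives at least $k/4$ disjoint pairs of indices to which (5) applies.

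Suppose that $F(v)\ge k$ along a sequence $\varepsilon\to0$. Lemma 2 applies, and the estimates below hold far enough along the sequence. Put
$$\ell_i=\int(1-\chi_i)e(u_i),\qquad\ell=\sum\ell_i,\qquad I_{ij}=\|\min(u_i,u_j)\|_q^p\quad(i\ne j).$$
Since $(1-\chi_i)+(1-\chi_j)\ge1$ and $\int(1-\chi_i)u_i^q\to0$, we have $I_{ij}\to0$.

*The energy saved.* On $\{w_i\le w_j\}$ we have $\chi_i\le1/2$. Therefore
$$A(\min(w_i,w_j))\le2t_i^p\ell_i+2t_j^p\ell_j.$$
As $t_i/t_j\to1$, (2) gives
$$I_{ij}\le3C_S(\ell_i+\ell_j).\tag{6}$$
Summing over the disjoint pairs and using (5),
$$\ell\ge\frac{kR\varepsilon^p}{12C_S}=4\theta kC_0\varepsilon^p>0.\tag{7}$$

*The mass lost.* Where $\chi_i<1$, some $j\ne i$ has $w_j\ge w_i$, and then $u_i\le2\min(u_i,u_j)$. By (6), $I_{ij}\to0$ and $q>p$,
$$\kappa-\beta_i\le C_0\varepsilon^p+2^q\sum_{j\ne i}I_{ij}^{q/p}=C_0\varepsilon^p+o(\ell).\tag{8}$$

*Conclusion.* Hölder's inequality applied to (4) gives $\kappa F(v)\le\sum\alpha_i^{1+\theta}\beta_i^{-\theta}$. Since $0\le\alpha_i\le\kappa-\ell_i$ and $\beta_i\to\kappa$,
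$$\alpha_i^{1+\theta}\beta_i^{-\theta}\le(\kappa-\ell_i)(\kappa/\beta_i)^\theta\le\kappa-\ell_i+2\theta(\kappa-\beta_i).$$
By (7) and (8), $\kappa F(v)\le k\kappa-\ell/2+o(\ell)<k\kappa$. This is a contradiction. $\square$

## 4. Proof of Theorem C

Assume that $J$ has no nonzero critical point. Homology and cohomology have coefficients in $\mathbb F$.

### 4.1. A descending flow

Let $X_k=\{\frac1k\sum_{i=1}^k\delta_{x_i}:x_i\in X\}$. This set is homeomorphic to the symmetric product $X^k/\mathfrak S_k$, which is a compact polyhedron.

Put $\sigma(u)=\|u\|\,\|F'(u)\|$. This is also invariant under positive multiples. Every $u\in\mathcal C$ has a positive multiple with $A=B=\kappa F$, and at that multiple $F'=(q\theta/\kappa)J'$. Hence $\sigma>0$ on $\mathcal C$, and (H2) gives:

**(P)** If $F(u_j)\to c$ and $\sigma(u_j)\to0$, then $c$ is a positive integer and $\operatorname{dist}(\mu(u_j),X_c)\to0$.

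A partition of unity gives a locally Lipschitz vector field $Z$ on $\mathcal C$ with
$$\|Z(u)\|\le\|u\|,\qquad F'(u)Z(u)\ge\sigma(u)/2.$$
Let $\Phi_\tau$ be the flow of $-Z$. Along it, $F$ decreases and $\log\|u\|$ is 1-Lipschitz. So on bounded time intervals the speed is bounded and $B$ is bounded away from zero. The flow thus exists for all $\tau\ge0$.

In the $L^1$ norm, $\mu(\Phi_\tau u)$ has speed at most $2q\|Z\|_q/\|(\Phi_\tau u)_+\|_q$. By (2), this is bounded on each sublevel set of $F$.

By (P), $\sigma$ is bounded away from zero on $F^{-1}[c,c']$ if $[c,c']$ contains no positive integer. Hence:

**(D)** For such an interval, $\Phi_T\{F\le c'\}\subset\{F<c\}$ for some $T$.

Set $W_k=\{F<k+\frac12\}$. Taking $c=0$ in (D) shows that $W_0=\emptyset$.

### 4.2. The cycles

Let $V$ be the $d$-skeleton of $K$. By (H1), choose a simplicial $d$-cycle $z$ in $V$ and a class $o\in H^d(X)$ with $\langle o,z\rangle=1$. Define
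$$Y_k=V^k\times\Sigma_k,\qquad P_k=Y_k/\mathfrak S_k,$$
where permutations act on points and weights simultaneously. Let $P_k'$ and $P_k''$ be the subsets where at least one, respectively at least two, weights vanish. Adding a point with weight zero defines a map
$$\iota:(V\times P_{k-1},V\times P_{k-1}')\to(P_k',P_k'').$$

**Lemma 4.** *There are classes $\omega_k\in H_{kd+k-1}(P_k,P_k')$ with $\omega_1=[z]$ and, for $k\ge2$,*
$$\partial\omega_k=\pm\iota_*([z]\times\omega_{k-1})\quad\text{in }H_*(P_k',P_k'').$$

*Proof.* We use polyhedral chains, identified under subdivision. Let $m=kd+k-1=\dim Y_k$. Choose an invariant triangulation such that a permutation preserving a simplex fixes it pointwise, and such that the orbits of simplices triangulate $P_k$. Iterated barycentric subdivision achieves this.

A point with nontrivial stabilizer has $a_i=a_j$ and $t_i=t_j$ for some $i\ne j$. Such points form a set of dimension at most $m-d-1\le m-2$. So $\mathfrak S_k$ acts freely on the simplices of dimensions $m$ and $m-1$. It follows that the transfer chain map
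$$\operatorname{tr}:C_*(P_k)\to C_*(Y_k)^{\mathfrak S_k},\qquad[s]\mapsto\sum_{g\in\mathfrak S_k}gs,$$
is bijective in these two degrees.

Consider $\zeta_k=z\times\dots\times z\times[\Sigma_k]$. A transposition multiplies this chain by $(-1)^{d+1}$, which equals 1 in $\mathbb F$ by (H1). We may therefore define the chain $\omega_k=\operatorname{tr}^{-1}\zeta_k$.

Since $\partial z=0$, the invariant chain $\partial\zeta_k$ lies on the faces $\{t_i=0\}$. Its part on $\{t_1=0\}=V\times Y_{k-1}$ is $\pm z\times\zeta_{k-1}$. If $c$ is a lift of $\omega_{k-1}$ to $Y_{k-1}$, then $\zeta_{k-1}=\sum_{g\in\mathfrak S_{k-1}}gc$. Hence
$$\partial\zeta_k=\pm\sum_{g\in\mathfrak S_k}g(z\times c)=\pm\operatorname{tr}\,\iota_\#(z\times\omega_{k-1}).$$
Injectivity of the transfer in degree $m-1$ gives $\partial\omega_k=\pm\iota_\#(z\times\omega_{k-1})$. In particular, $\omega_k$ is a relative cycle. $\square$

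Represent $o$ by a map $\gamma:X\to K(\mathbb F,d)$, with the Eilenberg–Mac Lane space realized as a topological abelian group. The map $\frac1k\sum\delta_{x_i}\mapsto\sum\gamma(x_i)$ defines a class $O_k\in H^d(X_k)$. Let
$$\pi:P_k\to X_k,\quad\pi[a,t]=\frac1k\sum\delta_{a_i},\qquad o_k=\pi^*O_k.$$
Then $o_1=o|_V$ and
$$\iota^*o_k=o_1\times1+1\times o_{k-1}.\tag{9}$$

Define $f_k:P_k\to\mathcal C$ by $f_k[a,t]=\max_it_iu_{a_i,\varepsilon}$. Then
$$f_k\circ\iota=f_{k-1}\circ\operatorname{pr},\tag{10}$$
where $\operatorname{pr}$ is the projection onto $P_{k-1}$. By Lemma 2 and (10), for small $\varepsilon$ the map $f_k$ sends $(P_k,P_k',P_k'')$ into $(W_k,W_{k-1},W_{k-2})$.

### 4.3. Localization

**Lemma 5.** *Fix $k\ge1$. For all small $\varepsilon$, the following holds in $H_*(W_k,W_{k-1})$: if $(f_k)_*\omega_k=0$, then $(f_k)_*(o_k\frown\omega_k)=0$.*

*Proof.* Write $f=f_k$ and $D(u)=\operatorname{dist}(\mu(u),X_k)$. A compact polyhedron is an absolute neighbourhood retract. So for some $r>0$ there is a retraction $\rho$ onto $X_k$ from its $2r$-neighbourhood in the probability measures.

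By (P), $\sigma\ge b>0$ on $\{|F-k|\le\frac12,\ D\ge r\}$. Along trajectories in $W_k$, the function $D$ is $C_1$-Lipschitz in time for some $C_1$. By Lemma 2, we can choose $\eta\in(0,\frac12)$ with $4C_1\eta/b<r$ such that, for all small $\varepsilon$, we have $F\circ f<k+\eta$ and
$$F(f(y))\ge k-\eta\quad\Longrightarrow\quad|\mu(f(y))-\pi(y)|<r.\tag{11}$$
Define the open sets
$$\mathcal A=\{F<k-\eta\},\qquad\mathcal N=W_k\cap\{D<2r\},\qquad\mathcal U=\mathcal A\cup\mathcal N.$$

A trajectory spends total time at most $4\eta/b$ in $\{|F-k|\le\eta,\ D\ge r\}$. During that time $D$ varies by less than $r$. Hence a trajectory that meets $\{F\le k+\eta,\ D<r\}$ stays in $\mathcal U$ from then on. This has two consequences.

- By (11), every trajectory starting in $f(P_k)$ stays in $\mathcal U$.
- For some $T$, $\Phi_T(W_k)\subset\mathcal U$. Indeed, (D) first brings $W_k$ into $\{F<k+\eta\}$. Within a further time $4\eta/b+1$, every trajectory meets $\mathcal A$ or $\{D<r\}$.

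Thus $f$ and $\Phi_T\circ f$ are homotopic as maps $(P_k,P_k')\to(\mathcal U,\mathcal A)$, and the second factors through $(W_k,W_{k-1})$. The hypothesis therefore gives $f_*\omega_k=0$ in $H_*(\mathcal U,\mathcal A)$.

By (11), the open sets
$$\mathcal A_0=f^{-1}(\mathcal A)\supset P_k',\qquad\mathcal N_0=\{y:|\mu(f(y))-\pi(y)|<r\}$$
cover $P_k$. By excision, $f_*$ factors as
$$H_*(P_k,P_k')\to H_*(P_k,\mathcal A_0)\cong H_*(\mathcal N_0,\mathcal N_0\cap\mathcal A_0)\xrightarrow{f_*}H_*(\mathcal N,\mathcal N\cap\mathcal A)\cong H_*(\mathcal U,\mathcal A).$$
The first two maps commute with the cap product by $o_k$. On $\mathcal N_0$, the homotopy $\rho((1-s)\,\mu\circ f+s\pi)$ shows that $o_k=f^*(\rho\circ\mu)^*O_k$. By naturality of the cap product,
$$f_*(o_k\frown\omega_k)=(\rho\circ\mu)^*O_k\frown f_*\omega_k=0\quad\text{in }H_*(\mathcal N,\mathcal N\cap\mathcal A).$$
This class therefore vanishes in $H_*(W_k,\mathcal A)$. By (D), the inclusion $W_{k-1}\subset\mathcal A$ is a homotopy equivalence. So the class vanishes in $H_*(W_k,W_{k-1})$ as well. $\square$

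### 4.4. The contradiction

Fix $\varepsilon$ small enough for Lemma 3, and for Lemma 5 with every $k\le k_0$. We show by descending induction that $(f_k)_*\omega_k=0$ in $H_*(W_k,W_{k-1})$.

By Lemma 3 and compactness, $\max F\circ f_{k_0}<k_0$. By (D), the flow deforms $f_{k_0}$ into $W_{k_0-1}$ through maps of pairs. This proves the claim for $k=k_0$.

Assume the claim for some $k\ge2$. By Lemmas 5 and 4, (9) and (10), we have in $H_*(W_{k-1},W_{k-2})$
$$0=\partial(f_k)_*(o_k\frown\omega_k)=\pm(f_{k-1})_*\operatorname{pr}_*\big((o_1\times1+1\times o_{k-1})\frown([z]\times\omega_{k-1})\big).$$
The first summand projects to $\pm\langle o,z\rangle\omega_{k-1}=\pm\omega_{k-1}$. The second projects to zero, because $[z]$ has positive degree. This proves the claim for $k-1$.

For $k=1$, Lemma 5 now gives $(f_1)_*(o_1\frown[z])=0$ in $H_0(W_1,W_0)=H_0(W_1)$. But this class has augmentation $\langle o,z\rangle=1$. This contradiction proves Theorem C. $\square$

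## 5. Truncated bubbles

We use two model spaces $\mathbf G$, each with a homogeneous dimension $Q$ and a homogeneous norm $|\xi|$. In both, $q=Qp/(Q-p)$ and $s=(Q-p)/(p-1)$.

**Euclidean space.** Here $\mathbf G=\mathbb R^N$, $Q=N$, and
$$U_\lambda(\xi)=c\lambda^{s/p}\big(\lambda^{p/(p-1)}+|\xi|^{p/(p-1)}\big)^{-(N-p)/p}.$$

**The quaternionic Heisenberg group.** Here $\mathbf G=\mathbb H^n\times\operatorname{Im}\mathbb H$, $p=2$, $Q=4n+6$, and $|(x,y)|=(|x|^4+|y|^2)^{1/4}$. With the conventions of [IMV2],
$$U_\lambda(x,y)=c\lambda^{s/2}\big((\lambda^2+|x|^2)^2+|y|^2\big)^{-s/4}.$$

In each case $c$ is chosen so that $\mathcal LU_\lambda=U_\lambda^{q-1}$, with $h=0$. Set
$$\kappa=\int U_\lambda^q=\int|\nabla U_\lambda|^p,\qquad\varepsilon=\lambda^{s/p}.$$
The number $\kappa$ does not depend on $\lambda$. We have $U_\lambda/\varepsilon\le c|\xi|^{-s}$, and $U_\lambda/\varepsilon\to c|\xi|^{-s}$ locally uniformly away from 0 as $\lambda\to0$.

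For fixed $\delta>0$ define
$$\hat u_\varepsilon=(U_\lambda-c\delta^{-s}\varepsilon)_+.$$
This is a Lipschitz function supported in $\{|\xi|\le\delta\}$.

**Lemma 6.** *The functions $\hat u_\varepsilon$ satisfy conditions (i)–(iii) of (H3) on $\mathbf G$, with centre $a=0$.*

*Proof.* (i) The upper bounds are clear. Since $s(q-1)>Q$, the function $U_1^{q-1}$ is integrable. By scaling, $\int U_\lambda^{q-1}=C\lambda^{(Q-p)/p}=C\varepsilon^{p-1}$. Hence
$$\int(U_\lambda^q-\hat u_\varepsilon^q)\le qc\delta^{-s}\varepsilon\int U_\lambda^{q-1}=C_0\varepsilon^p.\tag{12}$$

(ii) For $\varphi\ge0$, test the equation for $U_\lambda$ with $\varphi\min(m\hat u_\varepsilon,1)$. The term in which the second factor is differentiated is nonnegative. Dropping it and letting $m\to\infty$ gives (ii) with
$$g=(U_\lambda^{q-1}-\hat u_\varepsilon^{q-1})\mathbf 1_{\{\hat u_\varepsilon>0\}}.$$
Since $g^{q'}\le U_\lambda^q-\hat u_\varepsilon^q$, (12) gives $\|g\|_{q'}\to0$.

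(iii) By (12) and scaling, $\hat u_\varepsilon^q\,dv\to\kappa\delta_0$. Also
$$\hat u_\varepsilon/\varepsilon\to c(|\xi|^{-s}-\delta^{-s})_+$$
locally uniformly away from 0. This limit is not in $L^q$, because $sq>Q$. $\square$

## 6. Proof of Theorem A

Take $X=\overline\Omega$, $h=0$ and $E=W_0^{1,p}(\Omega)$. For small $\delta$, the compact manifold $K=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge2\delta\}$ is a deformation retract of both $\Omega$ and $X$.

**(H1).** The group $H_m(\Omega;\mathbb Z)$ is finitely generated. If it has positive rank, take $d=m$ and $\mathbb F=\mathbb Z/2$. Otherwise it has an element of some prime order $l$. By the universal coefficient theorem, both $H_m(\Omega;\mathbb Z/l)$ and $H_{m+1}(\Omega;\mathbb Z/l)$ are then nonzero. Take $\mathbb F=\mathbb Z/l$, and let $d$ be whichever of $m$ and $m+1$ is odd.

**(H2).** We use two published results.

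The first is the classification of entire solutions. Every nonzero nonnegative solution of $-\Delta_pu=u^{q-1}$ in $\mathcal D^{1,p}(\mathbb R^N)$ is a translate of some $U_\lambda$. See [CGS] for $p=2$, [DMMS, Ve] for $1<p<2$, and [Sc] for $2<p<N$.

The second is the global compactness theorem of Mercuri and Willem [MW, Theorem 1.2]. Combined with the classification, it reads as follows. Let $(u_j)\subset E$ be a Palais–Smale sequence for $\int|\nabla u|^p/p-|u|^q/q$ with $\|(u_j)_-\|_q\to0$. Then, along a subsequence,
$$u_j=u_0+\sum_{i=1}^kU_{ij}+o(1)\ \text{ in }\mathcal D^{1,p}(\mathbb R^N),\qquad A(u_j)\to A(u_0)+k\kappa.$$
Here $u_0\ge0$ is a critical point, and $U_{ij}=U_{\lambda_{ij}}(\cdot-x_{ij})$ with $x_{ij}\in\Omega$ and $\lambda_{ij}\to0$.

By (3), this theorem applies to a subsequence of any sequence as in (H2). In that situation $u_0=0$, so $B(u_j)=A(u_j)+o(1)\to k\kappa$. The nonnegative function $(\sum_iU_{ij})^q-\sum_iU_{ij}^q$ therefore has integral tending to zero. Hence $(u_j)_+^q-\sum_iU_{ij}^q\to0$ in $L^1$. Passing to a subsequence with $x_{ij}\to x_i\in X$ gives (H2).

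**(H3).** Take $u_{a,\varepsilon}=\hat u_\varepsilon(\cdot-a)$ for $a\in K$, and apply Lemma 6.

Theorem C gives a nonzero nonnegative weak solution. It is positive by standard regularity theory and the strong maximum principle [Va]. $\square$

## 7. Proof of Theorem B

By [Wa, IP], we may assume that $M$ is spherical and $\lambda(M)>0$. Let $\mathbf G$ be the quaternionic Heisenberg group, and take
$$X=K=M,\qquad p=2,\qquad q=\frac{2Q}{Q-2},\qquad h=\frac{Q-2}{4(Q+2)}\operatorname{Scal}_g.$$
Then $\mathcal L=-\Delta+h$ is the conformal sub-Laplacian. We use the following known facts.

**(F1) Conformal covariance** [Bi, Wa]. If $\bar g=\phi^{4/(Q-2)}g$, then $dv_{\bar g}=\phi^qdv_g$ and $\mathcal L_g(\phi u)=\phi^{q-1}\mathcal L_{\bar g}u$. In particular, a smooth positive solution of $\mathcal Lu=u^{q-1}$ gives a metric of constant qc scalar curvature.

**(F2) Subelliptic theory** [GV, IV, Wa]. The Folland–Stein embedding into $L^q$ holds on $M$ and on $\mathbf G$, and the embedding into $L^2_{\rm loc}$ is compact. Nonzero nonnegative finite-energy weak solutions of $\mathcal Lu=u^{q-1}$ are smooth and positive. So is a suitable first eigenfunction of $\mathcal L$ on $M$.

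**(F3) Classification** [IMV1, IMV2]. Every positive finite-energy solution of $-\Delta u=u^{q-1}$ on $\mathbf G$ is a left translate of some $U_\lambda$.

**(F4) Liouville's theorem** [CS, SW]. Every qc conformal diffeomorphism between connected open subsets of $S^{4n+3}=\mathbf G\cup\{\infty\}$ is the restriction of a unique element of $\Gamma=PSp(n+1,1)$.

Since $\lambda(M)>0$, the first eigenvalue of $\mathcal L$ is positive. Using the first eigenfunction as a conformal factor, we may assume $h>0$. Then (2) holds. Hypothesis (H1) holds with the mod 2 fundamental class of $M$. By Theorem C, (F1) and (F2), it remains to check (H3) and (H2).

### 7.1. Verification of (H3)

We need flat charts that depend continuously on their centre, up to rotation. Let $\Gamma_0\subset\Gamma$ be the stabilizer of $0\in\mathbf G$. By (F4), the germs of qc conformal charts $(M,a)\to(\mathbf G,0)$ form a principal $\Gamma_0$-bundle over $M$.

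The maximal compact subgroup $Sp(n)Sp(1)$ of $\Gamma_0$ acts on $\mathbf G$ by isometries preserving $|x|$ and $|y|$. The quotient of $\Gamma_0$ by this subgroup is diffeomorphic to $\mathbb R\times\mathbf G$, hence contractible. The structure group therefore reduces to $Sp(n)Sp(1)$.

Thus $M$ is covered by finitely many compact sets, on each of which we have a family of charts
$$\psi_a=\gamma_a\circ\psi,\qquad\psi_a(a)=0.$$
Here $\psi$ is a fixed chart and $\gamma_a\in\Gamma$ is continuous in $a$. Two choices at the same point $a$ differ near $a$ by an element of $Sp(n)Sp(1)$. By compactness and (F4), for small $\delta$ all the inverse charts are defined on $\{|\xi|<2\delta\}$, and these relations hold on that whole ball.

Write $\psi_a^*g_{\mathbf G}=\phi_a^{4/(Q-2)}g$ and define
$$u_{a,\varepsilon}=\phi_a\cdot(\hat u_\varepsilon\circ\psi_a),$$
extended by zero. Since $\hat u_\varepsilon$ is $Sp(n)Sp(1)$-invariant, this function does not depend on the choice of chart. It is continuous in $a$ as an element of $E$, because $\psi_a$ and $\phi_a$ vary continuously in $C^1$ within each family.

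By (F1), this transplantation preserves $A$ and $B$. It also preserves inequality (ii) and the $L^{q'}$ norm of its error term, which is multiplied by $\phi_a^{q-1}$. Finally, (iii) holds with $G_a=c\phi_a(|\psi_a|^{-s}-\delta^{-s})_+$. So Lemma 6 gives (H3).

### 7.2. Verification of (H2)

This is a standard bubbling argument in the manner of Lions and Struwe; compare [TF]. We give the details. Let $\mathcal D$ be the completion of $C_c^\infty(\mathbf G)$ in the norm $\|\nabla v\|_2$. Let $J_{\mathbf G}$ be the functional $J$ on $\mathcal D$, with $h=0$. Left translations and norm-preserving dilations leave $A$, $B$ and $\|J_{\mathbf G}'\|$ unchanged.

**Step 1.** *If $(v_j)$ is bounded in $\mathcal D$ and $\liminf\|v_j\|_q>0$, then after translations and dilations a subsequence has a nonzero weak limit.*

For $v=v_j$ and $i\in\mathbb Z$, let $v^{(i)}=\min((|v|-2^i)_+,2^i)$. Then
$$\sum_i\|\nabla v^{(i)}\|_2^2=\|\nabla v\|_2^2,\qquad|v|^q\le4^q\sum_i(v^{(i)})^q.$$
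The Folland–Stein inequality gives $\|v\|_q^q\le C\|\nabla v\|_2^2\sup_i\|v^{(i)}\|_q^{q-2}$. After a dilation, $w=v^{(0)}$ thus has $L^q$ norm bounded below. Also $\int w^2\le\int|v|^q\le C$.

Cover $\mathbf G$ by left translates $\mathcal B_l$ of the unit ball whose doubles have bounded overlap. Summing the localized Folland–Stein inequalities gives
$$\|w\|_q^q\le C\big(\|\nabla w\|_2^2+\|w\|_2^2\big)\sup_l\|w\|_{L^q(\mathcal B_l)}^{q-2}.$$
After a translation, the integral of $w^q$ over the unit ball is bounded below. Since $w^q\le w^2\le v^2$, local $L^2$ compactness proves the claim.

**Step 2.** *If $(v_j)$ is bounded in $\mathcal D$, $J_{\mathbf G}'(v_j)\to0$ and $B(v_j)\to m$, then $m$ is a nonnegative integer multiple of $\kappa$.*

Suppose $m>0$. By Step 1 we may assume that $v_j\to v\ne0$ weakly and a.e. The limit is a critical point, so $B(v)=\kappa$ by (3), (F2) and (F3). The Brezis–Lieb lemma, in its usual two forms, gives
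$$B(v_j-v)\to m-\kappa,\qquad(v_j)_+^{q-1}-(v_j-v)_+^{q-1}-v^{q-1}\to0\ \text{ in }L^{q'}.$$
As $\mathcal L$ is linear, $v_j-v$ satisfies the same hypotheses with $m-\kappa\ge0$ in place of $m$. After finitely many repetitions we reach 0.

**Step 3.** Suppose that $J$ has no nonzero critical point, and let $(u_j)$ be bounded in $E$ with $J'(u_j)\to0$. By (3), we may replace $u_j$ by its positive part. Every weak limit is a critical point, hence zero, so $u_j\to0$ in $L^2$. Pass to a subsequence with $u_j^q\,dv\to\nu$ weakly.

For smooth $\varphi$,
$$A(\varphi u_j)=\langle\mathcal Lu_j,\varphi^2u_j\rangle+\int|\nabla\varphi|^2u_j^2\to\int\varphi^2d\nu.$$
By (2), $(\int|\varphi|^qd\nu)^{2/q}\le C_S\int\varphi^2d\nu$. By approximation, this also holds for indicator functions of Borel sets. Every set of positive $\nu$-measure thus has measure at least $C_S^{-q/(q-2)}$, so $\nu$ is a finite sum of atoms.

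Let $x$ be an atom. Choose a smooth cutoff $0\le\varphi\le1$ that is supported in a flat chart, equals 1 near $x$, and vanishes near the other atoms. Then
$$J'(\varphi u_j)=\varphi J'(u_j)+(\varphi-\varphi^{q-1})u_j^{q-1}+[\mathcal L,\varphi]u_j.$$
The first term tends to zero in $E^*$. The second tends to zero in $L^{q'}$, because $\varphi-\varphi^{q-1}$ vanishes on the support of $\nu$. The third is $O(\|u_j\|_2)$ in $E^*$, because
$$\langle[\mathcal L,\varphi]u_j,w\rangle=\int u_j(2\nabla\varphi\cdot\nabla w+w\Delta\varphi).$$
Hence $J'(\varphi u_j)\to0$.

Transplant $\varphi u_j$ to $\mathbf G$ using (F1). This gives a bounded sequence $v_j\in\mathcal D$, supported in a fixed compact set, with $B(v_j)\to\nu(\{x\})$. Multiplication of test functions by a fixed cutoff is bounded on $\mathcal D$, so $J_{\mathbf G}'(v_j)\to0$. By Step 2, $\nu(\{x\})$ is an integer multiple of $\kappa$. This proves (H2), and with it Theorem B. $\square$
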